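\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Sp}{\widehat{\mathbb{C}}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\LB}{\mathcal{B}}
\newcommand{\cf}{\mathsf{M}}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ind}{ind}

\title{Random walk on planar maps with central charge one}
\author{Claude}
\date{Autonomous unpublished manuscript}

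\begin{document}
\maketitle

\begin{abstract}
In this paper, we study simple random walk on large planar maps weighted by the critical four-state Potts model, or equivalently by the fully packed $O(2)$ loop model. Rhodes and Vargas conjectured that this walk scales to the critical Liouville Brownian motion.

Starting from the recent convergence of the uniformized maps to the critical Liouville sphere \cite{OAI1}, we prove a quenched invariance principle: uniformly in the starting vertex, the walk converges to Brownian motion up to a change of time. The conductivity is exactly one, and the Green function of the walk converges to that of the critical Liouville Brownian motion. We deduce that the walk converges to this diffusion, on the time scale given by the number of edges, once the durations of its small macroscopic steps are replaced by their conditional means. Removing this averaging remains open.

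We also show that the square tiling of the map converges to critical Liouville quantum gravity, and that the relaxation time is of larger order than the number of edges.
\end{abstract}

{\footnotesize\noindent{\bf Key words or phrases:} random planar maps, critical Liouville quantum gravity, Liouville Brownian motion, invariance principle, homogenization.}

\tableofcontents

\section{Introduction}

\subsection{Physics motivations}

Two-dimensional gravity coupled to matter of central charge $c\le1$ has two descriptions. One sums over planar maps weighted by a critical lattice model. The other is Liouville quantum gravity, with parameter $\gamma\le2$. The value $c=1$, $\gamma=2$ is that of two-dimensional string theory, and it is the last value before the maps degenerate into trees. Rhodes and Vargas \cite{RV} constructed the diffusion of the continuum theory at this point, the critical Liouville Brownian motion (critical LBM). They conjectured that it is the scaling limit of random walk on conformally embedded maps weighted by the four-state Potts model or the $O(2)$ loop model.

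Several results of this kind are known for $c<1$. Gwynne, Miller and Sheffield \cite{GMS1,GMS2} proved that the walk on mated-CRT maps is Brownian up to a change of time, and Berestycki and Gwynne \cite{BG} identified the change of time. Holden \cite{Hol} proved convergence of the Tutte embedding of tree-weighted maps; see also \cite{HY}. Convergence to LBM for FK--Ising maps is proved in \cite{OAI2,OAI3}. These works use the mating-of-trees encoding of the surface. At $c=1$ this encoding degenerates: it needs a logarithmic renormalization \cite{DHPW}, and its limit no longer determines the surface \cite{AHPS}.

The geometry of four-state Potts maps was nevertheless identified in the preprint \cite{OAI1}. After uniformization, their area measure, distances and interfaces converge to the critical Liouville sphere with an independent $\mathrm{CLE}_4$. This does not determine the behaviour of the walk. A fine graph may conduct better in one direction than in another, or better in one region than in another, without any effect on these observables. To our knowledge, no invariance principle was known for a planar map model with $c=1$.

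\subsection{Strategy and results}

A diffusion is characterized by its exit distributions and its mean occupation measures. We show that both converge to those of the critical LBM (Theorems \ref{th:ip} and \ref{th:green}). We then recover the critical LBM from the walk with an averaged clock (Theorem \ref{th:lbm}). All our results take as an input the convergence of the area and of the interfaces from \cite{OAI1}, recalled as Theorem \ref{th:input}. We do not use the discrete estimates behind that theorem.

The proof rests on three surgeries. Each replaces a piece of the map at a bounded cost in probability. By classical distortion estimates, the size of the piece in the uniformized picture is determined up to a constant by the rest of the map. We can therefore operate near a Lebesgue typical point. These are the points that govern conduction, and they are invisible from a typical vertex.

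The first surgery draws a chord in a face. It yields an inequality that improves itself and bounds
$$\E\Big[\sum_x\deg(x)\,\diam(\text{cell of }x)^2\Big].$$
A moment of this type is a main hypothesis of \cite{GMS2}. Once it is bounded, the div--curl method of Murat and Tartar \cite{MT} produces a random measurable conductivity matrix $A(z)$ along subsequences.

The second surgery replaces the inside of a loop by its mirror image. If $A$ were not scalar, its eigendirections would make both sides of the loop rigid, and the loop would have an axis of symmetry. Loops of $\mathrm{CLE}_4$ have none.

The third surgery moves a loop one generation down in the nesting. This exchanges vertices and faces inside the loop, and so inverts the conductivity there. Hence $\det A=1$. The cost is bounded because the generating function of maps with three boundaries almost factorizes, coefficient by coefficient. The use of duality goes back to Dykhne \cite{Dyk}. It also fixes the constant in \cite{OAI2}, where the conductivity is first shown to be deterministic. We apply duality to one piece of the map, so we need no zero--one law.

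\subsection{Discussion about the clock}

We fall short of the full conjecture in one respect. We compute the mean time that the walk takes to make a small macroscopic step, but we do not prove a law of large numbers for these times. We have not excluded that a positive fraction of the edges lies in small traps which are rarely entered and slowly left. Weak convergence of the area measure does not detect such traps.

For FK--Ising maps, traps are excluded by showing that functions of bounded energy are compact in $L^2$ \cite{OAI2}. At $c=1$ this compactness is false. Wong \cite{Wong} showed that the generator of the critical LBM has $0$ in its essential spectrum, and Corollary \ref{cor:gap} below is a discrete counterpart of his result.

\section{Setup}

\subsection{Notations}

The letters $c,C$ denote positive constants that may change from line to line. The sphere $\Sp$ carries its round distance $\dist$. We write $D(z,r)$ for the Euclidean disk, except in Section \ref{sec:walk}, where it is the spherical disk. The rotation of $\R^2$ by $\pi/2$ is $J$.

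\subsection{The random maps and their geometric limit}

Let $M$ be a rooted planar map with $n$ edges, with self-loops and multiple edges allowed. Let $\omega$ be a set of edges, and $\omega^*$ the set of dual edges crossing the other edges. We sample $(M,\omega)$ with probability $2^{L}/Z_n$, where
$$L=k(\omega)+k(\omega^*)-1=2k(\omega)+|\omega|-|V(M)|$$
and $k$ counts connected components. This is the self-dual Fortuin--Kasteleyn model with $q=4$. The integer $L$ is the number of interfaces between $\omega$ and $\omega^*$, which we call {\it loops}.

The barycentric subdivision of $M$ has $4n$ triangles, called {\it flags}. The corners of a flag are a vertex, the midpoint of an edge and the centre of a face. Making every flag equilateral turns the sphere into a Riemann surface. The loops are drawn as disjoint simple curves, each flag being crossed by exactly one of them. We sample three independent points from the normalized area, the {\it marks}, and identify the surface with $\Sp$ by the conformal map sending them to $0,1,\infty$.

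A {\it configuration} $\cf$ is the decorated map with its marks, the root being forgotten. Its law is invariant under duality, which does not change the surface. We write $\mu_n$ for the normalized flag area and $\Gamma_n$ for the set of loops. Collections of loops converge if, for every $\eta>0$, their loops of diameter larger than $\eta$ can eventually be covered by a one-to-one matching in which matched loops are $\eta$-close, uniformly up to reparametrization.

\begin{theorem}[\cite{OAI1}, Theorems 1.1 and 1.2 and Section 2]\label{th:input}
The largest spherical diameter of a flag tends to $0$ in probability, and $(\mu_n,\Gamma_n)$ converges in law to $(\mu,\Gamma)$. Here $\Gamma$ is a whole-plane nested $\mathrm{CLE}_4$, independent of $\mu$. The probability measure $\mu$ has full support and no atoms. It is the critical chaos of the field $h$ of the critical Liouville sphere. Near each point of $\C\setminus\{0,1\}$, the law of $h$ modulo constants is absolutely continuous with respect to that of the whole-plane Gaussian free field modulo constants.
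\end{theorem}

We recall some properties of $\Gamma$ \cite{SW,KW}. Its law is M\"obius invariant. Its loops are disjoint Jordan curves containing no analytic arc, and finitely many have diameter above any given threshold. Each loop has infinitely many {\it children}, the maximal loops that it surrounds. A fixed point lies on no loop and is surrounded by arbitrarily small ones.

\subsection{Random walk and critical LBM}

The walk $Y$ chooses a uniform half-edge at its current vertex and runs along that edge in unit time. Its stationary law is $\pi_n(x)=\deg(x)/2n$, which has the same limit $\mu$ as $\mu_n$.

Let $B$ be Brownian motion on the round sphere. By \cite[Section 4]{RV}, the critical chaos does not charge polar sets, its logarithmic potential is finite almost everywhere for this measure, and its additive functional is strictly increasing. These properties are local, so they hold for $\mu$. Let $F$ be the continuous additive functional of $B$ with Revuz measure $\mu$. The critical LBM is $\LB=B\circ F^{-1}$.

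\begin{theorem}{\bf (Invariance principle).}\label{th:ip}
Let $T,\eta>0$. With probability tending to one, the configuration has the following property. For every vertex $x$, the walk started from $x$ can be coupled with $B$ started from $x$ and with an increasing homeomorphism $\tau$ of $\R_+$ so that
$$\Pb\Big(\sup_{t\le T}\dist(Y_{\tau(t)},B_t)>\eta\ \Big|\ \cf\Big)\le\eta .$$
\end{theorem}

For a round disk $D\subset\Sp$, let $G_n^D(x,y)$ be the expected number of visits to $y$ of the walk started from $x$ before it reaches a vertex outside $D$, divided by $\deg(y)$. Let $G^D(x,y)\sim\frac1{2\pi}\ln\frac1{|x-y|}$ be the Green function of $D$.

\begin{theorem}{\bf (Green function).}\label{th:green}
For every $\eta>0$, $\sup|G_n^D(x,y)-G^D(x,y)|\to0$ in probability. The supremum is over disks $D$ whose complement has radius at least $\eta$ and over vertices $x,y\in D$ with $\dist(x,\partial D\cup\{y\})\ge\eta$.
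\end{theorem}

With $n$ steps per unit of time, the mean occupation measure of the killed walk is $2G_n^D(x,y)\pi_n(dy)$. Away from $x$, it thus converges to $2G^D(x,y)\mu(dy)$, which is that of the critical LBM.

For small $\epsilon>0$, let $\sigma_0=0$, and let $\sigma_{k+1}$ be the first integer time after $\sigma_k$ at which $Y$ is at distance at least $\epsilon$ from $Y_{\sigma_k}$. Set $t_n^\epsilon(x)=\E_x[\sigma_1]/n$, the expectation being over the walk. Let $Y^{n,\epsilon}$ be the process which visits $Y_{\sigma_1},Y_{\sigma_2},\dots$ in turn and stays at $Y_{\sigma_k}$ for the time $t^\epsilon_n(Y_{\sigma_k})$.

\begin{theorem}{\bf (Critical LBM).}\label{th:lbm}
Start the walk from $\pi_n$. As $n\to\infty$ and then $\epsilon\to0$, the conditional law of $Y^{n,\epsilon}$ given $\cf$ converges in distribution, jointly with $(\mu_n,\Gamma_n)$, to the conditional law given $\mu$ of the critical LBM started from $\mu$. Paths carry the Skorokhod topology.
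\end{theorem}

The square tiling, or Smith embedding (see \cite{BGS}), is defined without uniformizing. Let $x_0,x_1,x_\infty$ be the vertices of the marked flags. Let $u_n$ be the potential of a unit current from $x_\infty$ to $x_0$, and $v_n$ its harmonic conjugate, a function on faces with values in $\R/\Z$. Normalize both to vanish on the flag marked $1$. On a flag with vertex $x$ and face $f$, set $\Phi_n=\exp(2\pi(u_n(x)+iv_n(f)))$.

\begin{corollary}\label{cor:smith}
We have $\sup_z\dist(\Phi_n(z),z)\to0$ in probability. In particular, the image of the flag area under $\Phi_n$ converges in law to $\mu$.
\end{corollary}

\begin{corollary}\label{cor:gap}
The spectral gap $\lambda_n$ of the walk satisfies $n\lambda_n\to0$ in probability.
\end{corollary}

For FK--Ising maps, $n\lambda_n$ has a positive limit in law \cite{OAI2}.

\section{Degrees seen from a Lebesgue typical point}

A {\it site} is a vertex or a face. If $y$ is a site or an edge, its {\it star} $\St(y)$ is the union of the closed flags with a corner at $y$. There are $2k_y$ of them, where $k_y=\deg(y)$ for a site and $k_y=2$ for an edge. For a site $w$, let $s(w)$ be the spherical diameter of $\St(w)$. For an edge $e$, let $s(e)$ be the largest value of $s$ at its endpoints and adjacent faces. We locate an edge at its midpoint. The purpose of this section is to control
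$$\nu_n=\sum_e s(e)^2\delta_e .$$

\subsection{Preliminary results about surgeries}

\begin{lemma}\label{lem:weights}
A decorated map with three marked flags has probability $\kappa_n2^L$, where $\kappa_n\le C\kappa_{n+1}$.
\end{lemma}

\noindent{\it Proof.} A marked flag destroys all automorphisms, so $\kappa_n=2n/((4n)^3Z_n)$. We must show that $Z_{n+1}\le CZ_n$, and may assume $n\ge2$. A map with $n+1$ edges has $n+3$ sites of total degree $4(n+1)$, so at least $(n+1)/5$ sites have degree at most $4$. A face of degree at most $4$ is adjacent to an edge that is not a bridge, since otherwise the map is a tree with at most two edges. By duality and invariance under rerooting, with probability bounded below the root edge is not a bridge and has such a face on its left. Delete this edge and root the map at the corner it leaves. This operation is at most $8$-to-one and changes $L$ by at most one.\qed

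\begin{lemma}\label{lem:koebe}
Let $H,H'\subset\Sp$ be compact and let $\psi:\Sp\setminus H\to\Sp\setminus H'$ be a conformal bijection fixing those of the points $0,1,\infty$ that are not in $H$.
\begin{enumerate}
\item The spherical diameters satisfy $\diam H'\le C\diam H$.
\item Suppose that $H\subset D(z,r)$, where $z$ is in a fixed compact subset of $\C\setminus\{0,1\}$ and $r$ is small enough. Then $|\psi(w)-w|<r$ for $2r\le|w-z|\le1$. In particular $H'\subset D(z,3r)$ and $\psi^{-1}(D(z,3r))\subset D(z,5r)$.
\end{enumerate}
\end{lemma}

\noindent{\it Proof.} For 1, we may assume that $d=\diam H$ is small. An annulus of modulus $\frac1{2\pi}\ln(c/d)$ then separates $H$ from two of the marks. Its image separates $H'$ from the same two marks. By Teichm\"uller's extremal problem \cite[Chapter 4]{Ahl}, the product of the spherical diameters of the two complementary components of this image is at most $Cd$.

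For 2, write $\psi(w)=\alpha w+\beta+\alpha r\sum_{k\ge1}b_k\zeta^{-k}$, where $\zeta=(w-z)/r$. By the area theorem, the sum has modulus at most $(|\zeta|^2-1)^{-1/2}$. The conditions $\psi(0)=0$ and $\psi(1)=1$ give $\alpha=1+O(r^2)$ and $\beta=O(r^2)$. The estimate follows. The inclusions follow by considering the images of the circles of radii $2r$ and $5r$.\qed

\subsection{The moment estimate}

For $p\ge0$, set $T_p(n)=\E\big[\sum_w k_w^p\,s(w)^2\big]$, the sum being over sites.

\begin{proposition}\label{prop:moment}
We have $\sup_nT_6(n)<\infty$.
\end{proposition}

\noindent{\it Proof.} We first claim that
\begin{equation}\label{chord}
T_{p+1}(n)\le C_p\,T_p(n+1).
\end{equation}
By duality it suffices to treat faces. In a face $f$ of degree $k$, choose a corner and an integer $j$ with $\lfloor k/3\rfloor\le j\le\lceil2k/3\rceil$. There are at least $k^2/3$ choices. Draw an oriented edge, not in $\omega$, from this corner to the corner $j$ steps further. This leaves $L$ unchanged and splits $f$ into faces $f_1,f_2$ with degrees between $k/3$ and $2k$. Every old flag is still present, so we may keep the marks. The complements of $\St(f)$ and of $\St(f_1)\cup\St(f_2)$ are isometric, and Lemma \ref{lem:koebe} gives $s(f)\le C(s(f_1)+s(f_2))$. Hence
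$$k^{p+1}s(f)^2\le C_p\sum_{\text{chords}}\big(k_{f_1}^{p-1}s(f_1)^2+k_{f_2}^{p-1}s(f_2)^2\big).$$
The old configuration and the chord are determined by the new configuration and one of its oriented edges. A face $f'$ is adjacent to at most $2k_{f'}$ oriented edges. Summing and using Lemma \ref{lem:weights} proves \eqref{chord}.

Next we compare diameters with areas, in the spirit of \cite{GR}. Let $y$ be a site or an edge, and $a_y$ the spherical area of $\St(y)$. Give the flags side length one. The points of $\St(y)$ at distance less than $\sqrt3/2$ from $y$ form a cone of angle $2\pi k_y/3$, which is conformally the unit disk. In this coordinate, the set $N_y$ of points at distance at most $1/\sqrt3$ is the disk of radius $(2/3)^{3/k_y}\le1-c/k_y$. A meromorphic function on the unit disk which covers an area $a$ less than half of the sphere has spherical derivative at most $C\sqrt a/(1-|\zeta|)$ at $\zeta$. This is Dufresnoy's inequality \cite[Chapter 6]{Hay}. Thus $(\diam N_y)^2\le Ck_y^2a_y$, a bound which is trivial if $a_y$ exceeds half of the sphere. A flag is covered by the sets $N_y$ of its three corners, and they all contain its centre. Therefore
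\begin{equation}\label{area}
s(w)^2\le C\sum_{\text{flags of }\St(w)}\ \sum_{\text{corners }y}k_y^2a_y .
\end{equation}
Summing over $w$ gives $\sum_ws(w)^2\le C\sum_yk_y^3a_y$. Now $\sum_ya_y\le C$, and $a_y\le Cs(y)^2$ for a site. By the Cauchy--Schwarz inequality, $T_0(n)\le C+CT_6(n)^{1/2}$.

Put $\theta_n=\max(1,T_6(n))$. Six applications of \eqref{chord} give $\theta_n\le C\theta_{n+6}^{1/2}$, hence $\theta_n\le C^2\theta_{n+6j}^{2^{-j}}$ for every $j$. Since trivially $\theta_m=O(m^6)$, we conclude by letting $j\to\infty$.\qed

\begin{corollary}\label{cor:tame}
The random measures $\nu_n$ are tight. Every subsequential limit is almost surely absolutely continuous with respect to spherical area.
\end{corollary}

\noindent{\it Proof.} Moving mass within a star does not affect limits, so it suffices to consider $\sum_wk_ws(w)^2\delta_w$. Its expected mass is bounded. Fix $K\ge2$. The sites with $k_w>K$ contribute an expected mass at most $T_2(n)/K$. For the others we use \eqref{area}. The terms with $k_y>K^2$ contribute at most $CT_4(n)/K$. The remaining terms, moved to $y$, are bounded by $CK^7\sum_ya_y\delta_y$, which converges to a multiple of the area. The singular part of a limit thus has expected mass at most $C/K$.\qed

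\section{The conductivity matrix}\label{sec:cond}

Nothing is random in this section. We consider a sequence of configurations, each read in a M\"obius coordinate, and we now measure $s(e)$ in the Euclidean metric. The sequence is {\it tame}, with density $\rho\in L^1_{loc}(\C)$, if the stars meeting any given compact set have diameters tending uniformly to $0$ and $\nu_n\to\rho\,dz$ vaguely.

\subsection{Preliminary results about discrete holomorphic functions}

A function on vertices, or on faces, is extended to be constant on their stars. For an oriented edge $e$, the dual edge $e^*$ crosses $e$ from right to left. We write $du(e)$ and $dv(e^*)$ for increments. The energy measure of $u$ is $\sum_edu(e)^2\delta_e$, each edge being counted once.

For a continuum $\gamma$, let $E(\gamma)$ be the set of edges whose star meets $\gamma$. The edges whose stars contain a given point form a connected subgraph, so $E(\gamma)$ is connected. Hence
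\begin{equation}\label{osc}
\osc_\gamma u\le\sum_{e\in E(\gamma)}|du(e)| .
\end{equation}
Each $e\in E(\gamma)$ is within distance $s(e)$ of $\gamma$. This and the next lemma also hold for functions on faces.

\begin{lemma}\label{lem:compact}
Consider a tame sequence, and functions $u_n$ whose energy measures converge vaguely on a disk to a Radon measure $\En$.
\begin{enumerate}
\item After subtracting constants, a subsequence converges in $L^1_{loc}$ to some $u\in W^{1,1}_{loc}$. For every Borel set $U$,
\begin{equation}\label{grad}
\Big(\int_U|\nabla u|\Big)^2\le C\,\En(U)\int_U\rho .
\end{equation}
\item If the $u_n$ are harmonic and $\int_{D(z,t)}\rho=O(t^2)$ as $t\to0$, then $\lim_{r\to0}\limsup_n\osc_{D(z,r)}u_n=0$.
\end{enumerate}
In particular, if $\rho$ is bounded and the $u_n$ are harmonic, the convergence is locally uniform and $u$ is continuous and in $H^1_{loc}$.
\end{lemma}

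\noindent{\it Proof.} The set of $z$ such that $e\in E([z,z+\xi])$ has area at most $Cs(e)(|\xi|+s(e))$. For $U$ compact, \eqref{osc} and the Cauchy--Schwarz inequality give
$$\limsup_n\int_U|u_n(z+\xi)-u_n(z)|\,dz\le C|\xi|\Big(\En(U')\int_{U'}\rho\Big)^{1/2},$$
where $U'$ is the closed $|\xi|$-neighbourhood of $U$. The terms containing $s(e)^2$ tend to zero uniformly in $\xi$. The Riesz--Kolmogorov criterion gives compactness. Letting $\xi\to0$ gives \eqref{grad} for the distributional gradient, which is therefore absolutely continuous.

For 2, fix a small $r_0$. If $2r<t<r_0$, the maximum principle and \eqref{osc} bound $\osc_{D(z,r)}u_n$ by the sum of $|du_n|$ over $E(\partial D(z,t))$. Integrating against $dt/t$, we get
$$\ln\frac{r_0}{2r}\ \limsup_n\osc_{D(z,r)}u_n\le C\Big(\int_{r<|w-z|<2r_0}\frac{\rho(w)}{|w-z|^2}\,dw\Big)^{1/2}\le C\Big(\ln\frac1r\Big)^{1/2}.$$
Finally, if $\rho$ is bounded, differentiating \eqref{grad} gives $|\nabla u|^2dz\le C\En$.\qed

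\begin{lemma}\label{lem:wedge}
Consider a tame sequence. Let $u_n$ be functions on vertices and $v_n$ functions on faces, with locally bounded energies on a disk. Suppose that they converge locally uniformly to continuous functions $u,v\in H^1_{loc}$. Then, vaguely,
$$\sum_edu_n(e)\,dv_n(e^*)\,\delta_e\to du\wedge dv=(\nabla u\cdot J^{-1}\nabla v)\,dz .$$
\end{lemma}

\noindent{\it Proof.} Let $\chi$ be smooth with compact support. We evaluate a vertex function on an edge by averaging over its endpoints, so that the product rule is exact. The flow $e\mapsto dv_n(e^*)$ has no divergence. Hence $\sum\chi\,du_n\,dv_n=-\sum u_n\,d\chi\,dv_n$. Replacing $u_n$ on the right by a smooth function $g$ within $\eta$ of $u$ costs $O(\eta)$, because $\sum|d\chi||dv_n|$ is bounded.

Now $\sum g\,d\chi\,dv_n=\sum_fv_n(f)c_f$, where $c_f$ is the sum of $g\,d\chi$ counterclockwise around $f$. Join the successive vertices of $f$ by straight segments, and let $\ind_f$ be the winding number of this polygon. By the trapezoid rule and Stokes' formula,
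$$c_f=\int\ind_f\,dg\wedge d\chi+O\Big(\sum_{e\in\partial f}s(e)^3\Big).$$
The errors sum to $o(1)$. The function $\ind_f$ is supported within distance $s(f)$ of $f$, and $\int|\ind_f|\le k_fs(f)^2$, which has a locally bounded sum. Moreover $\sum_f\ind_f=1$ almost everywhere on the support of $\chi$, the sum being over the faces that meet a slightly larger disk. Indeed, straightening the boundary of their union does not change its winding number there.

It follows that $\sum_fv_n(f)c_f\to\int v\,dg\wedge d\chi=\int g\,d\chi\wedge dv$. Letting $\eta\to0$, we obtain the limit $-\int u\,d\chi\wedge dv=\int\chi\,du\wedge dv$.\qed

\medskip
A {\it pair} on a disk, or on $\C$, is a sequence $(u_n,v_n)$ with locally bounded energies such that, on each compact subset and for large $n$,
\begin{equation}\label{CR}
du_n(e)=dv_n(e^*).
\end{equation}
Both functions are then harmonic. Conversely, harmonic functions $u_n$ with locally bounded energies on a disk can be completed to a pair. Limits of pairs are taken in $L^1_{loc}$.

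\begin{definition}
A sequence is {\it flat with conductivity} $A$, a $2\times2$ matrix, if it is tame with bounded density and if, for each $p\in\R^2$, some pair on $\C$ converges to $(p\cdot z,\,JAp\cdot z)$.
\end{definition}

\begin{lemma}\label{lem:flat}
For a flat sequence, $A$ is symmetric and positive definite. Every subsequential limit $(u,v)$ of a pair on a disk satisfies $\nabla v=JA\nabla u$ almost everywhere.
\end{lemma}

\noindent{\it Proof.} Let $(u_n',v_n')$ be the pair associated with $p$. By \eqref{CR}, $du_n(e)\,dv_n'(e^*)=du_n'(e)\,dv_n(e^*)$. Lemmas \ref{lem:compact} and \ref{lem:wedge} give $\nabla u\cdot Ap=p\cdot J^{-1}\nabla v$, that is, $\nabla v=JA^T\nabla u$. Applying this to the linear pairs gives $A=A^T$. By Lemma \ref{lem:wedge}, the energy measure of $u_n'$ tends to $(p\cdot Ap)\,dz$. So \eqref{grad} gives $|p|^2\le Cp\cdot Ap$.\qed

\subsection{Defining the conductivity at almost every point}

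For a rational disk $D$ and $p\in\R^2$, let $u_n^{D,p}$ be harmonic at the vertices in $D$ and equal to $p\cdot z$ at the others. By the Dirichlet principle, its energy in $D$ is at most $|p|^2\int_D\rho+o(1)$. Complete it to a pair on $D$, the conjugate having mean zero on the concentric disk of half the radius. We call these the {\it test pairs}. They are linear in $p$, so countably many of them determine the others.

The {\it blow-up} of a configuration at $(z,r)$ is the same configuration in the coordinate $\zeta=(\cdot-z)/r$. We will need a finite version of flatness. A configuration is {\it $(k,K,A)$-flat} in the coordinate $\zeta$ if $|A|\le K$ and:
\begin{itemize}
\item the stars meeting $D(0,k)$ have diameter at most $1/k$;
\item $\nu_n(D)\le K\,\mathrm{Leb}(D)$ for every disk $D\subset D(0,k)$ of radius at least $1/k$;
\item for each basis vector $p$, there is a solution of \eqref{CR} on $D(0,k)$ which is uniformly within $1/k$ of $(p\cdot\zeta,JAp\cdot\zeta)$ and has energy at most $Kj^2$ in $D(0,j)$ for $j=1,\dots,k$.
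\end{itemize}
If $\cf_k$ is $(k,K,A_k)$-flat, then a subsequence of $(\cf_k)$ is flat with conductivity $\lim A_k$.

\begin{proposition}\label{prop:A}
Consider a tame sequence along which the test pairs and their energy measures converge. There is a measurable field $A(z)$ of symmetric positive definite matrices with the following properties.
\begin{enumerate}
\item For almost every $z$ there is $K(z)$ such that, for every $k$, the blow-up at $(z,r)$ is $(k,K(z),A(z))$-flat when $r$ is small enough and $n$ is then large enough.
\item Every subsequential limit $(u,v)$ of a pair satisfies $\nabla v=JA\nabla u$ almost everywhere.
\end{enumerate}
\end{proposition}

\noindent{\it Proof.} Let $u^{D,p}$ be the limit of $u_n^{D,p}$. We claim that for almost every $z$, the vectors $\nabla u^{D,p}(z)$ with $z\in D$ span $\R^2$. Where they do not, let $\xi(z)$ be a measurable unit vector orthogonal to all of them, and set $\xi=0$ elsewhere. Suppose that $z_0$ is a Lebesgue point of $\rho$ and $\xi$, with $p=\xi(z_0)\ne0$. Since $u^{D,p}\in W^{1,1}_{loc}(\C)$ equals $p\cdot z$ outside $D$,
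$$\mathrm{Leb}(D)=\int_Dp\cdot\nabla u^{D,p}=\int_D(p-\xi)\cdot\nabla u^{D,p}.$$
Let $D\ni z_0$ shrink, and put $U=D\cap\{|\xi-p|>\eta\}$. Then $\int_U\rho=o(\mathrm{Leb}(D))$. By \eqref{grad}, the set $U$ contributes $o(\mathrm{Leb}(D))$ to the last integral, and $D\setminus U$ contributes $O(\eta\,\mathrm{Leb}(D))$. This is a contradiction for small $\eta$, and the claim follows.

For almost every $z$, take the first two test pairs, in a fixed enumeration, whose limits $(u^i,v^i)$ have independent gradients $\nabla u^i(z)$. Define $A(z)$ by $\nabla v^i(z)=JA(z)\nabla u^i(z)$ for $i=1,2$. Almost every $z$ is moreover a Lebesgue point of $\rho$, a point of $L^1$-differentiability of these four functions \cite[Section 6.1]{EG}, and a point where their energy measures have finite upper density.

Fix such a $z$. Let $r_j\to0$, and let $n_j$ grow fast enough. The blow-ups at $(z,r_j)$ are tame with constant density $\rho(z)$. The functions $(u^i_{n_j}(z+r_j\zeta)-u^i(z))/r_j$ tend to $\nabla u^i(z)\cdot\zeta$, and likewise for $v^i$. Their limiting energy in $D(0,t)$ is at most $C(z)t^2$, and the convergence is locally uniform by Lemma \ref{lem:compact}. Taking linear combinations, we see that the blow-ups are flat with conductivity $A(z)$. They are also $(k,K(z),A(z))$-flat for large $j$, for some $K(z)$ which does not depend on $k$ or on the sequences. This proves 1, and Lemma \ref{lem:flat} shows that $A(z)$ is symmetric and positive definite.

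For 2, blow up the given pair in the same way, at a point where it has the same differentiability and density properties, and apply Lemma \ref{lem:flat}.\qed

\section{Identification of the conductivity}

We return to the random maps. By Theorem \ref{th:input}, Corollary \ref{cor:tame} and the estimate in the proof of Lemma \ref{lem:compact}, the test pairs and their energy measures are tight. From any sequence of sizes we can thus extract a subsequence along which they converge in law, jointly with $\mu_n,\Gamma_n,\nu_n$ and the largest flag diameter. We arrange that the same holds for the sizes $n+1$. By the Skorokhod representation theorem, we may assume that each of these two convergences is almost sure. Proposition \ref{prop:A} then applies to both. Let $A(z)$ be the conductivity for the sizes $n$. The purpose of this section is to prove:

\begin{theorem}\label{th:id}
Almost surely, $A(z)$ is the identity for almost every $z$.
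\end{theorem}

\subsection{Background on nested loops and maps with three boundaries}

We recall the nested loop decomposition \cite{BBG}. A {\it cluster} is a component of $\omega$ or of $\omega^*$, viewed as a planar map. Each loop runs between a face of a primal cluster and a face of a dual cluster. The flags it crosses are grouped two by two into triangles, each with its base on one of the two clusters and its apex on the other. These triangles form the {\it ring} of the loop. There are $2n$ triangles in all.

Conversely, take planar maps, match their faces according to a tree, and join matched faces by arbitrary rings. Once we declare one of these maps to be primal or dual, we obtain a decorated map, in which adjacent clusters have opposite types. The {\it filling} of a face of a cluster consists of its ring and of everything beyond the ring, without the types. It is {\it rooted} if a side of the face is distinguished.

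Let $W(a,b)$ and $W(a,b,c)$ count planar maps with two, respectively three, labelled boundary faces of the given degrees. Each boundary has a distinguished side, and each other face of degree $k$ has weight $g_k$. We use the classical formula \cite[Chapter 3]{Eyn}, \cite[Chapter 2]{Bou}
\begin{equation}\label{cyl}
W(a,b)=\sum_{j\ge1}j\,P_{a,j}P_{b,-j},\qquad P_{k,j}=[t^j]\,(t+S+R/t)^k,
\end{equation}
where the formal series $R,S$ in the variables $g_k$ solve
\begin{equation}\label{RS}
R=1+\sum_{k\ge1}g_kP_{k-1,-1},\qquad S=\sum_{k\ge1}g_kP_{k-1,0}.
\end{equation}
For bipartite maps, $W(a,b,c)$ is exactly a product over the three boundaries \cite{CF}. We need a substitute for general maps. Write $\preceq$ for inequality of all coefficients.

\begin{lemma}\label{lem:pants}
For all positive integers $a,b,c,a',b',c'$,
$$W(a,b,c)\,W(a',b',c')\preceq\sum_{j,j'\in\{0,1\}}W(a,b,c'+j')\,W(a',b',c+j).$$
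\end{lemma}

\noindent{\it Proof.} Let $N$ be the Jacobian matrix of the right-hand sides of \eqref{RS} with respect to $(R,S)$. Its entries have nonnegative coefficients and no constant term. Differentiating \eqref{RS} gives
$$\partial_{g_c}\binom RS=\sum_{m\ge0}N^m\binom{P_{c-1,-1}}{P_{c-1,0}}.$$
By \eqref{cyl}, $W(a,b)$ is a polynomial in $R,S$ with nonnegative coefficients. Therefore
$$W(a,b,c)=c\,\partial_{g_c}W(a,b)=c\,(\alpha_{ab}P_{c-1,-1}+\beta_{ab}P_{c-1,0}),$$
where the series $\alpha_{ab},\beta_{ab}\succeq0$ do not depend on $c$. The definition of $P$ gives $P_{c-1,-1}\preceq P_{c,0}$ and $P_{c-1,0}\preceq RP_{c-1,0}\preceq P_{c,-1}$. Hence
$$W(a,b,c)\preceq(\alpha_{ab}+\beta_{ab})\cdot c\,(P_{c-1,-1}+P_{c-1,0})\preceq W(a,b,c)+W(a,b,c+1).$$
Apply the first inequality to both factors, exchange the terms depending on $c$ and $c'$, and apply the second inequality.\qed

\subsection{Two surgeries}

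Fix a closed disk $\Delta$ inside one of the neighbourhoods of Theorem \ref{th:input}. Countably many such disks cover $\C\setminus\{0,1\}$. Let $\Pb_n$ be the law of $(\cf,z)$, where $\cf$ has $n$ edges and $z$ is an independent uniform point of $\Delta$. Let $r$ be small.

For a loop $\ell$, let $I(\ell)$ be the union of the flags that it surrounds without crossing them. Let $H(\ell)$ be the union of $I(\ell)$ and the ring of $\ell$. A {\it fork} consists of a loop $\ell_0$, two children $\ell_1,f_1$ of $\ell_0$, and two children $\ell_2,f_2$ of $\ell_1$. It is {\it $\eta$-heavy} at $(z,r)$ if $H(\ell_0)\subset D(z,r)$ and each of $I(f_1),I(f_2),I(\ell_2)$ has $\mu_n$-mass at least $\eta\,\mu_n(D(z,5r))$.

We consider two ways of producing a new configuration $\cf'$ with a fork.
\begin{itemize}
\item {\it Reflection.} The loop $\ell_0$ lies in a face of the cluster outside it. Root this face by a rule that depends only on the complement of its filling. Replace the rooted filling by its mirror image.
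\item {\it Exchange.} Keep the part outside $\ell_0$, with the marks, the rings of $\ell_0$ and $\ell_1$, and the filling at $\ell_2$. Interchange the fillings at $f_1$ and $f_2$, adding at most one triangle to each of their rings. The clusters just inside $\ell_0$ and $\ell_1$, and the fillings of their other faces, may be changed arbitrarily, provided that $\cf'$ has $n$ or $n+1$ edges.
\end{itemize}
In both cases the surface outside $H(\ell_0)$ is unchanged, so Lemma \ref{lem:koebe} applies. In an exchange, $I(f_1)$ reappears in $\cf'$ with the roles of vertices and faces interchanged.

\begin{lemma}\label{lem:count}
Choose one of the surgeries. Let $\mathcal G$ be an event on which $(\cf,z)$ has an $\eta$-heavy fork. Let $\mathcal G'$ be the set of all $(\cf',z)$ that can be obtained from elements of $\mathcal G$ by this surgery at such a fork. Then
$$\Pb_n(\mathcal G)\le C\eta^{-5}\big(\Pb_n(\mathcal G')+\Pb_{n+1}(\mathcal G')\big).$$
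\end{lemma}

\noindent{\it Proof.} Fix $z$ and the positions of the marks within their flags. We first bound the number of forks of a given $\cf'$ that can arise. Measure area in flags. By Lemma \ref{lem:koebe}, the new fork lies in $D(z,3r)$, and the area of this disk in $\cf'$ exceeds that of $D(z,5r)$ in $\cf$ by at most $4$. So each loop of the new fork surrounds a fraction at least $\eta/2$ of the area of $D(z,3r)$. The loops in $D(z,3r)$ with this property form a forest with at most $2/\eta$ leaves. It has at most $2/\eta$ branch points, and each node has at most $2/\eta$ children. There are thus at most $(2/\eta)^5$ possible forks.

Reflection is an involution on configurations with a fork and preserves $L$. This proves the lemma in that case.

For the exchange, the cluster inside $\ell_0$ has boundary faces $\ell_0,\ell_1,f_1$, of degrees $a,b,c$. The cluster inside $\ell_1$ has boundary faces $\ell_1,\ell_2,f_2$, of degrees $a',b',c'$. Root these six faces, and compensate by dividing the weight by $abca'b'c'$. A {\it class} consists of the following rooted data: the outside of $\ell_0$ with its ring, the ring of $\ell_1$, and the fillings at $\ell_2,f_1,f_2$. Substitute
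$$g_k=\sum_{\text{rooted fillings of a face of degree }k}2^{\#\text{loops}}\,x^{\#\text{triangles}} .$$
If the data of a class contain $L_0$ loops and $2n-m$ triangles, its configurations have total weight
$$\frac{2^{L_0}}{abca'b'c'}\,[x^m]\,W(a,b,c)\,W(a',b',c').$$

Duplicating the triangle based on the root side is an injection from rooted fillings of degree $c$ to those of degree $c+1$. Hence the term $(j,j')$ of Lemma \ref{lem:pants} counts rooted configurations in which the two fillings have been interchanged and $j+j'$ triangles added. The number of triangles is even, so these configurations have $n$ or $n+1$ edges. Each of them is obtained by an exchange from every member of the class. Their compensating factor differs from the original one by a factor at most $4$, and each of them comes from at most four classes. Sum over the classes that contain an element of $\mathcal G$ with an $\eta$-heavy fork, and use Lemma \ref{lem:weights}.\qed

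\subsection{Surgery at a typical point}

In a blow-up, we restrict the area measure to $D(0,6)$ and normalize it to give mass one to $D(0,5)$. Call a pair formed by a measure on $D(0,6)$ and a loop collection {\it admissible} if:
\begin{itemize}
\item the loops are disjoint Jordan curves in $\C$, finitely many above any spherical diameter, and none has an axis of symmetry;
\item the measure has full support, has no atoms and charges no loop.
\end{itemize}

\begin{lemma}\label{lem:adm}
For every $\theta>0$ there are $\eta>0$ and a compact set $\mathcal K$ of admissible pairs such that the following holds for every $k$, every small $r$, and all $n$ large enough depending on $k$ and $r$. With $\Pb_n$-probability at least $1-\theta$, the blow-up of $(\mu_n,\Gamma_n)$ at $(z,r)$ is within $1/k$ of $\mathcal K$, and there is an $\eta$-heavy fork at $(z,r)$.
\end{lemma}

\noindent{\it Proof.} Let $Q$ be the joint law of the normalized critical chaos of a whole-plane free field and an independent copy of $\Gamma$. Under $Q$, the unit disk contains a fork, and no loop is charged, by independence.

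Let us check that no loop has an axis of symmetry. The M\"obius and anti-M\"obius maps preserving a given loop form a closed subgroup. This subgroup is discrete, since a one-parameter subgroup would produce an analytic arc in the loop. So the loop is symmetric with respect to at most countably many circles. After a uniform rotation of the sphere, almost surely none of these passes through $\infty$. Since $\Gamma$ is rotation invariant, $Q$ is carried by admissible pairs.

The free field modulo constants and $\Gamma$ are invariant under translations and dilations. By Theorem \ref{th:input}, the laws of the blow-ups of $(\mu,\Gamma)$ are therefore absolutely continuous with respect to $Q$, uniformly in $z\in\Delta$ and in small $r$. Indeed, their densities are conditional expectations of a single integrable variable. We can thus choose $\mathcal K$ and $\eta$ so that the conclusions hold for $(\mu,\Gamma)$, with $2\eta$ in place of $\eta$ and with probability $1-\theta/2$.

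It remains to see that a fork of $\Gamma$ gives a fork of $\Gamma_n$ for large $n$. If Jordan curves converge uniformly to a Jordan curve, then by winding numbers each compact subset of either side of the limit is eventually on the same side of the approximations. So nesting is preserved. A discrete loop lying between the approximations of a parent and a child would be matched with a third loop of $\Gamma$ lying between them, which is impossible.\qed

\begin{proposition}\label{prop:transfer}
Let $\mathcal A$ be a compact set of matrices such that $A(z)\in\mathcal A$ with positive probability. For either surgery, there are $\eta>0$ and deterministic $\cf_k,\cf_k',z_k$ and $r_k\to0$ such that:
\begin{enumerate}
\item $\cf_k'$ is obtained from $\cf_k$ by this surgery at an $\eta$-heavy fork at $(z_k,r_k)$;
\item the two sequences of blow-ups at $(z_k,r_k)$ are flat, with conductivities $A\in\mathcal A$ and $A'$;
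\item in both sequences, the measure and the loops converge to an admissible pair.
\end{enumerate}
\end{proposition}

\noindent{\it Proof.} Call $(\cf,z)$ {\it $(k,K,\mathcal K)$-good} if its blow-up at $(z,r)$ is $(k,K,A)$-flat for some matrix $A$, and its measure and loops are within $1/k$ of $\mathcal K$. Below, each probability bound holds for every $k$, for $r$ small enough and then $n$ large enough in our subsequence.

By Proposition \ref{prop:A}, Lemma \ref{lem:adm} and Fatou's lemma, there are $p_0,\eta>0$, $K_0$ and $\mathcal K_0$ such that $\Pb_n(\mathcal G)\ge p_0$. Here $\mathcal G$ is the event of being $(k,K_0,\mathcal K_0)$-good with a matrix in $\mathcal A$ and of having an $\eta$-heavy fork. Lemma \ref{lem:count} gives $\Pb_n(\mathcal G')+\Pb_{n+1}(\mathcal G')\ge3\theta$, where $\theta>0$ does not depend on $k,r,n$.

For the same reasons there are $K_1$ and $\mathcal K_1$ such that being $(k,K_1,\mathcal K_1)$-good has probability at least $1-\theta$ under both $\Pb_n$ and $\Pb_{n+1}$. So $\mathcal G'$ contains a good element. For each $k$, choose one with $r\le1/k$, together with an element of $\mathcal G$ from which it comes. Then pass to a subsequence.\qed

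\subsection{The conductivity is the identity}

\noindent{\it Proof of Theorem \ref{th:id}.} Take sequences as in Proposition \ref{prop:transfer}, and work in the blown-up coordinates. In both sequences, the loops of the fork lie in $D(0,3)$ and surround a mass bounded below. The limit measures have no atoms, so the diameters of these loops are bounded below. Along a subsequence they converge to Jordan curves. Let $\Lambda$ and $\Lambda'$ be the two limits of $\ell_0$.

We first pass to the limit in the identifications between the two surfaces. Let $\psi_k$ be the conformal identification of the complements of $H(\ell_0)$. It is eventually defined on each compact subset of the exterior of $\Lambda$, and its inverse on each compact subset of the exterior of $\Lambda'$. By Lemma \ref{lem:koebe}, both are locally bounded, and $|\psi_k(\zeta)-\zeta|\le1$ for $2\le|\zeta|\le1/r_k$. Along a subsequence, $\psi_k$ converges to a conformal bijection $\psi$ between the two exteriors.

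Let $\chi_k$ be the identification of $I(\ell)$ with its copy in $\cf_k'$, where $\ell=\ell_0$ for a reflection and $\ell=f_1$ for an exchange. It is anticonformal in the first case and conformal in the second. Let $U,U'$ be the interiors of the limits of $\ell$ and of its copy. The maps $\chi_k$ and $\chi_k^{-1}$ are bounded, and are eventually defined on compact subsets of $U$ and of $U'$. The limit measures do not charge $\partial U$ or $\partial U'$. Hence some compact subset of $U$ contains more than half of the flags of $I(\ell)$ for large $k$, and the same is true in $U'$. So $\chi_k$ sends a point of the first compact set into the second. The limits of $\chi_k$ and $\chi_k^{-1}$ along a subsequence are therefore nonconstant and inverse to each other. We obtain a bijection $\chi:U\to U'$, anticonformal or conformal.

Next we transport the linear pairs of the first sequence. Their images under $\psi_k$ are pairs for the second sequence on small disks outside $\Lambda'$. Let $O_\psi(\zeta)$ be the orthogonal factor of the differential of $\psi$. Lemma \ref{lem:flat} gives
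\begin{equation}\label{out}
A'=O_\psi(\zeta)\,A\,O_\psi(\zeta)^{-1}\qquad\text{outside }\Lambda .
\end{equation}

Suppose that $A(z)$ is not scalar with positive probability. Choose $\mathcal A$ without scalar matrices, and use reflection. A solution $(u,v)$ of \eqref{CR} becomes the solution $(u,-v)$ in the mirror image. Hence $A'=O_\chi(\zeta)AO_\chi(\zeta)^{-1}$ inside $\Lambda$. Since $A$ has distinct eigenvalues, only finitely many orthogonal matrices conjugate it to $A'$. Thus $O_\psi$ and $O_\chi$ are constant. A holomorphic function with constant argument is constant, so $\psi$ is a direct similarity and $\chi$ an indirect one. Both map $\Lambda$ onto $\Lambda'$. Then $\psi^{-1}\circ\chi$ is an indirect similarity preserving the bounded curve $\Lambda$, that is, a reflection in a line. This contradicts admissibility.

So $A(z)$ is scalar. Suppose that it is not the identity with positive probability. Choose $\mathcal A$ to consist of matrices $\sigma\,\mathrm{Id}$ with $\sigma>0$ and $\sigma\ne1$, and use the exchange. By \eqref{out}, $A'=A=\sigma\,\mathrm{Id}$. In the copy of $I(f_1)$, vertices and faces are interchanged, so a solution $(u,v)$ of \eqref{CR} becomes the solution $(v,-u)$. The relation $\nabla v=\sigma J\nabla u$ reads $\nabla(-u)=\sigma^{-1}J\nabla v$, and it is preserved by the conformal map $\chi$. Lemma \ref{lem:flat} gives $A'=\sigma^{-1}\mathrm{Id}$. Hence $\sigma=1$, a contradiction.\qed

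\section{Convergence of the random walk}\label{sec:walk}

It suffices to prove almost sure statements along the subsequences of the previous section, so we fix a realization. By Theorem \ref{th:id}, Proposition \ref{prop:A} and Weyl's lemma, $u+iv$ is holomorphic whenever $(u,v)$ is a subsequential limit of a pair. This property and tameness hold in every fixed M\"obius coordinate.

\subsection{Harmonic functions and paths}

The measure $\mu$ is singular, so we must now remove the exceptional set of Lebesgue measure zero.

\begin{lemma}\label{lem:unif}
If a pair converges in $L^1_{loc}$, then it converges locally uniformly.
\end{lemma}

\noindent{\it Proof.} The limit $(u,v)$ is smooth. By symmetry it suffices to exclude that $z_n\to z$ and $u_n(z_n)\ge u(z)+2\eta$ along a subsequence. Choose $r$ so that $u\le u(z)+\eta$ on $D(z,2r)$. By the maximum principle, there is a path from the vertex at $z_n$ to $\partial D(z,r)$ on which $u_n\ge u(z)+2\eta$. Along a subsequence, these paths converge in the Hausdorff sense to a continuum $\gamma$ which is not a point.

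If $w$ is a Lebesgue point of $\rho$ and $w_n\to w$, then $u_n(w_n)\to u(w)$ by Lemma \ref{lem:compact}. So $\gamma$ contains no such point and has zero area. We may assume that its vertical projection is an interval of length $l>0$.

Let $U\subset D(z,2r)$ be an open neighbourhood of $\gamma$. Take a horizontal line through the interior of this interval on which almost every point is a Lebesgue point of $\rho$. Its intersection with $\gamma$ is covered by finitely many segments in $U$, each containing a Lebesgue point. For large $n$, one of these segments meets the path. By \eqref{osc}, the sum of $|du_n|$ over the edges whose stars meet the line within $U$ is at least $\eta-o(1)$. Integrating over lines and using Fatou's lemma, we get
$$l\eta\le\liminf_n\sum_{e:\,\St(e)\cap U\ne\emptyset}2s(e)|du_n(e)|\le C\Big(\int_{\overline U}\rho\Big)^{1/2}.$$
The right-hand side tends to $0$ as $U$ shrinks to $\gamma$.\qed

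\medskip
\noindent{\it Proof of Theorem \ref{th:ip}.} Let $x_n\to z$ be vertices, and let $\varphi$ be smooth. Let $u_n$ be harmonic in $D(x_n,\epsilon)$ and equal to $\varphi$ outside. It is bounded, and its energy is bounded by the Dirichlet principle. A subsequential limit is in $W^{1,1}$, equals $\varphi$ outside $D(z,\epsilon)$, and is harmonic inside. It is therefore the Poisson extension of $\varphi$. By Lemma \ref{lem:unif}, $\E_{x_n}[\varphi(Y_{\sigma_1})]=u_n(x_n)$ converges to the mean of $\varphi$ on $\partial D(z,\epsilon)$.

Let $\hat\sigma_k$ be the analogue of $\sigma_k$ for $B$. By the Markov property, $(Y_{\sigma_k})_{k\le K}$ is close in law to $(B_{\hat\sigma_k})_{k\le K}$ for large $n$, and by compactness this is uniform in the starting vertex. Choose $K$ so that $\hat\sigma_K>T$ with probability at least $1-\eta/2$. Couple the two chains so that they stay within $\epsilon$ of each other with probability at least $1-\eta/2$. Let $\tau$ be piecewise linear with $\tau(\hat\sigma_k)=\sigma_k$. On these two events, $Y\circ\tau$ and $B$ stay within $4\epsilon$ on $[0,T]$. Take $\epsilon=\eta/4$.\qed

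\subsection{The Green function}

\begin{lemma}\label{lem:res}
The effective resistance between two paths whose diameters are bounded below is bounded as $n\to\infty$.
\end{lemma}

\noindent{\it Proof.} Otherwise there are functions $u_n$ with values in $[0,1]$ and energy tending to $0$, equal to $0$ on one path and to $1$ on the other. By Lemma \ref{lem:compact}, a subsequence tends to a constant in $L^1$. In a suitable coordinate and along a further subsequence, the second path meets every horizontal segment across a fixed rectangle. Integrating \eqref{osc} over these segments shows that $u_n\to1$ in $L^1$ on the rectangle. So the constant is $1$. By the same argument it is $0$.\qed

\medskip
\noindent{\it Proof of Theorem \ref{th:green}.} Let $D_n\to D$ and $x_n\to z\in D$, and set $u_n=G_n^{D_n}(x_n,\cdot)$. We have $\sum_ed\chi\,du_n=\chi(x_n)$ whenever $\chi$ vanishes outside $D_n$. In particular,
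\begin{equation}\label{trunc}
\sum_ed(u_n\wedge t)^2\le\sum_ed(u_n\wedge t)\,du_n\le t .
\end{equation}
Let $t_n$ be the maximum of $u_n$ outside $D(z,r)$. By the maximum principle, $u_n\ge t_n$ on a path from $x_n$ to $\partial D(z,r)$. The function $(u_n\wedge t_n)/t_n$ equals $1$ on this path, vanishes outside $D_n$, and has energy at most $1/t_n$. By Lemma \ref{lem:res}, $t_n$ is bounded. So $u_n$ and its energy are bounded away from $z$.

A subsequential limit $u$ is nonnegative and harmonic in $D\setminus\{z\}$, with zero trace on $\partial D$. By B\^ocher's theorem, $u=\alpha G^D(z,\cdot)$. Let $\chi$ be smooth, compactly supported in $D$, and equal to $1$ near $z$. Apply Lemmas \ref{lem:unif} and \ref{lem:wedge} to $\chi$ and to local conjugates of $u_n$, with a partition of unity. This gives
$$1=\sum_ed\chi\,du_n\to\int\nabla\chi\cdot\nabla u=\alpha .$$
The convergence is locally uniform in $D\setminus\{z\}$ by Lemma \ref{lem:unif}. It extends up to $\partial D$ by the maximum principle.\qed

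\medskip
\noindent{\it Proof of Corollary \ref{cor:smith}.} As in \eqref{trunc}, the truncation of $u_n$ between levels $t<t'$ has energy at most $t'-t$. Sublevel sets are connected to $x_0$, and superlevel sets to $x_\infty$. By Lemma \ref{lem:res}, $u_n$ and its energy are bounded on compact subsets of $\C\setminus\{0\}$. A limit is harmonic there and vanishes at $1$. By the maximum principle, it is bounded above near $0$ and below near $\infty$. It is therefore $\alpha\ln|z|$, and the flux computation above gives $\alpha=1/2\pi$. By Lemma \ref{lem:unif}, $\Phi_n(z)\to z$ locally uniformly in $\C\setminus\{0\}$. The maximum principle extends this to the whole sphere.\qed

\medskip
\noindent{\it Proof of Corollary \ref{cor:gap}.} Take a small disk $D$ away from the marks with $\mu(\overline D)<1/2$. For the critical chaos, every open set almost surely contains disks $D(z,r)$ for which $\mu(D(z,r))\ln\frac1r$ is arbitrarily large \cite[Theorem 1.6 and Section 4]{Wong}. Choose them in the concentric disk of half the radius of $D$. Let $x_n\to z$, and put $t=\frac1{4\pi}\ln\frac1r$ and $\varphi_n=G_n^D(x_n,\cdot)\wedge t$. If $r$ is small and $n$ is large, then $\varphi_n=t$ on $D(z,r)$, by Theorem \ref{th:green} and superharmonicity. Since $\varphi_n$ vanishes outside $D$, \eqref{trunc} gives
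$$\limsup_nn\lambda_n\le\limsup_n\frac{\sum_e(d\varphi_n)^2}{2\,\mathrm{Var}_{\pi_n}(\varphi_n)}\le\frac1{t\,\mu(D(z,r))}.$$
This can be made arbitrarily small.\qed

\subsection{The Liouville clock}

\noindent{\it Proof of Theorem \ref{th:lbm}.} Start $B$ from $\mu$. We have
$$t_n^\epsilon(y)=2\int G_n^{D(y,\epsilon)}(y,w)\,\pi_n(dw),\qquad\text{and we set}\qquad t^\epsilon(y)=2\int G^{D(y,\epsilon)}(y,w)\,\mu(dw).$$
Fix $\epsilon$. We claim that $(Y_{\sigma_k},t_n^\epsilon(Y_{\sigma_k}))_{k\ge1}$ converges in law to $(B_{\hat\sigma_k},t^\epsilon(B_{\hat\sigma_k}))_{k\ge1}$. The positions converge by the proof of Theorem \ref{th:ip}. By Theorem \ref{th:green}, it suffices to show that the points $w$ within a small distance $\eta$ of $Y_{\sigma_k}$ contribute little.

Given $Y_{\sigma_{k-1}}=x$, these points lie in the closed $2\eta$-neighbourhood $U$ of $\partial D(x,\epsilon)$. The walk stays in $D(x,3\epsilon)$ from time $\sigma_{k-1}$ to time $\sigma_{k+1}$. So the conditional mean of their contribution is at most
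$$2\int_UG_n^{D(x,3\epsilon)}(x,w)\,\pi_n(dw)\le C\pi_n(U).$$
An atomless measure charges at most countably many circles, and the law of $B_{\hat\sigma_{k-1}}$ has no atoms. Hence this bound tends to $0$ in probability as $n\to\infty$ and then $\eta\to0$. The same bound holds for $B$, and the claim follows. The function $t^\epsilon$ is bounded below because $\mu$ has full support. Thus $Y^{n,\epsilon}$ converges to the process $\LB^\epsilon$ which stays at $B_{\hat\sigma_k}$ for the time $t^\epsilon(B_{\hat\sigma_k})$, for $k\ge1$.

It remains to let $\epsilon\to0$. Condition on the starting point, at which the potential of $\mu$ is finite. Fix $T$, and let $\tau$ be the first time after $T$ at which $B$ is at distance $1/2$ from $B_T$. The process $\bar F=F(\cdot\wedge\tau)$ is continuous, increasing and integrable. For $\hat\sigma_k\le T$ and small $\epsilon$, the conditional mean of $\bar F(\hat\sigma_{k+1})-\bar F(\hat\sigma_k)$ given the past is $t^\epsilon(B_{\hat\sigma_k})$.

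Consider the martingale obtained by centring the increments of $\bar F\wedge N$ along the times $\hat\sigma_k$. Its variance is at most $N$ times the mean of the largest increment, which tends to $0$ with $\epsilon$. The increasing process $(\bar F-N)_+$ and its compensator have the same total mean, which is small for large $N$. Therefore
$$\sup_{k:\,\hat\sigma_k\le T}\Big|F(\hat\sigma_k)-\sum_{j<k}t^\epsilon(B_{\hat\sigma_j})\Big|\to0\quad\text{in probability.}$$
The term $j=0$ tends to $0$, and $F$ is a homeomorphism of $\R_+$. Hence $\LB^\epsilon\to B\circ F^{-1}$ locally uniformly in probability.\qed

\section{Further remarks}

Proposition \ref{prop:moment} does not use Theorem \ref{th:input}, and the loop weight $2$ plays no role in it or in Lemma \ref{lem:count}. The value $q=4$ enters through the limiting loops. They are simple and disjoint, so each side of a loop is a single domain on which the rigidity argument applies.

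To remove the averaging from Theorem \ref{th:lbm}, one would have to control the first step, which we discarded. The estimate we lack is that, for $x$ sampled from $\pi_n$, the mean exit time $t_n^\epsilon(x)$ tends to $0$ in probability as $n\to\infty$ and then $\epsilon\to0$. Its continuum counterpart follows from the capacity estimate of \cite{RV}. The discrete version involves all scales between one edge and the whole map around a typical vertex, and our arguments do not reach it.

\end{document}
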